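\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\om}{\Omega}
\newcommand{\va}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\lda}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\fS}{\mathbf{S}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
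\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{q}[thm]{Question}

\title[Point defects in biaxial nematics]{Landau-de Gennes model with biaxial vacuum: absence and existence of point defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The vacuum manifold of a biaxial nematic has trivial second homotopy group, so topology gives no reason for point defects. We show that their occurrence in energy minimizers depends on the elastic energy. For the one-constant energy, and for all energies close to it, there are no point defects, whatever the eigenvalues of the vacuum. This was known for a single ratio of eigenvalues. It follows from a regularity theorem for minimizing harmonic maps into the three-sphere with any left-invariant metric of non-negative scalar curvature. In contrast, for an open set of elastic energies and of boundary data, every minimizer has a point defect, although the data have smooth extensions. The model defect is explicit, and we find the exact value of the twist modulus at which it becomes minimizing and beyond which it survives perturbation. Both results apply to limits of Landau-de Gennes minimizers with sextic potentials.
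\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
In a nematic liquid crystal the molecules single out one axis at each point (the uniaxial phase) or three orthogonal axes (the biaxial phase). The Landau-de Gennes theory describes both phases by a field $\Q$ with values in the space $\Ss_0$ of symmetric traceless $3\times3$ matrices. Equilibria in a domain $\om\subset\R^3$ minimize
\begin{equation}\label{energy}
E_\va(\Q,\om)=\int_\om\Big(F(\Q,\na\Q)+\frac1{\va^2}f_b(\Q)\Big)\ud x,
\end{equation}
where the elastic density $F$ is smooth and is quadratic in $\na\Q$. A common choice is
\begin{equation}\label{L1234}
F=\frac{L_1}2|\na\Q|^2+\frac{L_2}2|\dv\Q|^2+\frac{L_3}2\pa_k\Q_{ij}\pa_j\Q_{ik}+\frac{L_4}2\Q_{ij}\,\pa_i\Q:\pa_j\Q,
\end{equation}
and $F=\frac12|\na\Q|^2$ is called the one-constant density. The continuum theory of biaxial nematics has twelve bulk elastic constants \cite{GV84}, so \eqref{L1234} covers only part of it. Densities with coefficients of higher degree in $\Q$ were studied in \cite{LMT87}.

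Throughout the paper we fix distinct numbers $\lda_1,\lda_2,\lda_3$ with zero sum, and set
$$
\D:=\diag\{\lda_1,\lda_2,\lda_3\},\qquad\cN:=\{\RR\D\RR^\T:\RR\in\mathrm{SO}(3)\}.
$$
We call $\cN$ a biaxial vacuum manifold. We assume that $f_b\geq0$ is smooth, vanishes exactly on $\cN$, has positive definite Hessian in the directions normal to $\cN$, and stays away from zero at infinity. Every $\cN$ arises from a sextic potential of this kind, for instance
$$
f_b(\Q)=(\tr\Q^2-\tr\D^2)^2(\tr\Q^2+3\tr\D^2)+(\tr\Q^3-\tr\D^3)^2.
$$

For uniaxial vacua, the limit $\va\to0^+$ was analyzed by Majumdar and Zarnescu \cite{MZ10} for bounded energy, and by Canevari \cite{C17} for logarithmic energy. Canevari asked what happens for sextic potentials. Wang and Zhang \cite{WZ24} treated the one-constant density and eigenvalues $(r_*,-r_*,0)$. General vacua are covered by Canevari, Fu, and Wang \cite[Theorem 1.2]{CFW26}, whose result reads as follows in our setting. Let $F=\frac12|\na\Q|^2$, let $\om$ be bounded, and let $\Q_\va$ be local minimizers of \eqref{energy} with
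\begin{equation}\label{logbound}
E_\va(\Q_\va,\om)\leq M(|\log\va|+1),\qquad\|\Q_\va\|_{L^\infty(\om)}\leq M.
\end{equation}
Along a sequence $\va_n\to0^+$, the energy densities divided by $|\log\va_n|$ converge to a measure, whose support $\cS_{\mathrm{line}}$ is the set of line defects. In $\om\setminus\cS_{\mathrm{line}}$, the maps $\Q_{\va_n}$ converge in $H^1_\loc$ to a locally minimizing harmonic map $\Q_0$ into $\cN$. The convergence is locally uniform away from the singular set $\cS_{\mathrm{pts}}$ of $\Q_0$, which is the set of point defects.

Uniaxial point defects are forced by topology. A biaxial vacuum is covered by $\Ss^3$, so $\pi_2(\cN)=0$, and the homotopy classification lists no point defects \cite{M79}. However, a singularity that can be removed by a deformation may still be preferred by the energy. This leads to the following question.

\begin{q}\label{question}
Can an energy minimizing biaxial nematic have point defects?
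\end{q}

Schoen and Uhlenbeck \cite{SU84} proved that minimizing harmonic maps from three-dimensional domains into the round $\Ss^3$ are smooth; see \cite{K26} for bi-invariant metrics on other groups. The metric of $\cN$ is never round. Fu, Wang, Wang, and Zhang \cite{FWWZ26} recently showed that $\cS_{\mathrm{pts}}=\emptyset$ for the one-constant density and eigenvalues $(r_*,-r_*,0)$. In that case $\cN$ is covered by a Berger sphere, and their second variation argument uses its additional circle symmetry. No other biaxial vacuum has this symmetry. For unequal elastic constants we know only of partial regularity results, such as \cite{LLW20}.

We show that the answer to Question \ref{question} is no for the one-constant density and every $\cN$, and yes for an open set of other densities.

To state the results, regard $\Ss^3$ as the group of unit quaternions and $\R^3$ as the space of imaginary quaternions. Let $\RR_ux:=ux\bar u$. The map $\Pi(u):=\RR_u\D\RR_u^\T$ is a covering $\Ss^3\to\cN$, whose fibers are the cosets $uQ_8$ of the quaternion group. For $u:\om\to\Ss^3$, let $\G=\G(u)$ and $\K=\K(u)$ be the $3\times3$ matrices with columns
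$$
\G_k:=(\pa_ku)\,\bar u,\qquad\K_k:=\bar u\,\pa_ku=\RR_u^\T\G_k.
$$

\begin{defn}[Frank densities]
A Frank density is a smooth function $W(u,\G)$ on $\Ss^3\times\R^{3\times3}$ that is a positive definite quadratic form in $\G$. We write $\|W\|$ for the $C^2(\Ss^3)$ norm of its coefficients. An elastic density $F$ that is positive definite at the points of $\cN$ determines a Frank density $W_F$ by $F(\Pi(u),\na\Pi(u))=W_F(u,\G(u))$.
\end{defn}

\begin{defn}[Minimizers and point defects]
A map $u\in H^1(B,\Ss^3)$ is a minimizer for $W$ in a ball $B$ if it minimizes $\int_BW(u,\G(u))\ud x$ among maps in $H^1(B,\Ss^3)$ with the same trace. It is a local minimizer in $\om$ if it is a minimizer in each ball $B\subset\subset\om$. A point defect of $u$ is a point with no neighborhood in which $u$ is smooth. We use the same terms for maps into $\cN$.
\end{defn}

For a positive definite matrix $\J=\diag\{J_1,J_2,J_3\}$, set $W^\J:=\sum_k\K_k\cdot\J\K_k$. This is the Dirichlet density of a left-invariant metric on $\Ss^3$, and every left-invariant metric has this form up to isometry. By Milnor's formulas \cite{M76}, the scalar curvature is non-negative exactly when
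\begin{equation}\label{scal}
J_1^2+J_2^2+J_3^2\leq2(J_1J_2+J_2J_3+J_3J_1).
\end{equation}

\begin{thm}\label{absence}
Assume \eqref{scal}. There exist $\delta,C>0$, depending only on $\J$, with the following property. If $\|W-W^\J\|<\delta$, then every local minimizer $u$ for $W$ in an open set $\om\subset\R^3$ is smooth, and $|\na u(x)|\leq C/\dist(x,\pa\om)$.

In particular, minimizing harmonic maps from $\om$ into $\Ss^3$ are smooth for every left-invariant metric of non-negative scalar curvature.
\end{thm}

The one-constant density gives equality in \eqref{scal} for every $\cN$. Thus all biaxial vacua lie exactly on the boundary of the range of Theorem \ref{absence}.

\begin{cor}\label{absenceLdG}
For every biaxial vacuum manifold $\cN$ there exist $\delta,C>0$ such that the following properties hold.
\begin{enumerate}
\item If $F=\frac12|\na\Q|^2$ and the local minimizers $\Q_\va$ satisfy \eqref{logbound}, then $\cS_{\mathrm{pts}}=\emptyset$. Hence $\Q_{\va_n}\to\Q_0$ locally uniformly in all of $\om\setminus\cS_{\mathrm{line}}$. Moreover, $|\na\Q_0(x)|\leq C/\dist(x,\pa\om\cup\cS_{\mathrm{line}})$.
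\item If $F$ is given by \eqref{L1234} with $|L_2|+|L_3|+|L_4|<\delta L_1$, then all $\cN$-valued local minimizers of $\int F$ are smooth.
\end{enumerate}
\end{cor}

We turn to existence. For $\ga\geq0$, consider
\begin{equation}\label{Wgamma}
W_\ga:=|\G|^2+\ga(\tr\G)^2=\frac18\sum_{i=1}^3|\na\n_i|^2+\frac\ga{16}\Big(\sum_{i=1}^3\n_i\cdot\curl\n_i\Big)^2,
\end{equation}
where $\n_i=\RR_ue_i$ are the three axes of the nematic. This is a frame-indifferent biaxial energy in which a pure twist costs $1+\ga$ times as much as a pure splay or bend. Let
$$
h(x):=\frac x{|x|}\in\Ss^3,\qquad\Q_{\mathrm H}:=\Pi(h)=\RR_h\D\RR_h,\qquad\RR_h=2\frac{x\otimes x}{|x|^2}-\I.
$$
We call $h$ the biaxial hedgehog. It carries no topological charge: it is the limit, as $b\to0^+$, of the smooth maps $h^b:=(b+x)/\sqrt{b^2+|x|^2}$.

\begin{thm}\label{existence}
Let $\ga\geq0$.
\begin{enumerate}
\item If $\ga<1/3$, then $h$ is not a minimizer for $W_\ga$ in $B_1$.
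\item If $\ga=1/3$, then $h$ is a minimizer for $W_\ga$ in $B_1$, and so is every $h^b$.
\item If $\ga>1/3$, then $h$ is the only minimizer for $W_\ga$ in $B_1$ with its trace.
\item If $\ga>1/3$, there exists $\delta=\delta(\ga)>0$ with the following property. Let $W$ be a Frank density and $g\in C^1(\pa B_1,\Ss^3)$, with
$$
\|W-W_\ga\|<\delta,\qquad\|g-h\|_{C^1(\pa B_1)}<\delta.
$$
Then every minimizer $u$ for $W$ with trace $g$ has exactly one point defect $x_0$ in $B_{1/2}$. The map $u$ is discontinuous at $x_0$, and $1\leq|x-x_0||\na u(x)|\leq2$ for $0<|x-x_0|\leq1/4$.
\end{enumerate}
\end{thm}

No symmetry of $W$ or $g$ is assumed in the last part, so the defect survives small changes of all the elastic constants. By the second part, this fails at $\ga=1/3$. The persistence of uniaxial defects rests on their degree \cite{AL88,HL89}, whereas the defect here is held in place by the energy alone. The field $\RR_h$ was used by Gastel \cite{G19} to construct a singular weak solution in Cosserat elasticity. To our knowledge, no singular energy minimizer was previously known in the biaxial theory.

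\begin{cor}\label{existenceLdG}
For every biaxial vacuum manifold $\cN$ there exist a frame-indifferent polynomial density $F_0\geq c_0|\na\Q|^2$, $c_0>0$, and a number $\delta>0$ with the following property. Let $F\geq c|\na\Q|^2$ for some $c>0$, and let $\Q_b\in C^1(\pa B_1,\cN)$, with
$$
\|W_F-W_{F_0}\|<\delta,\qquad\|\Q_b-\Q_{\mathrm H}\|_{C^1(\pa B_1)}<\delta.
$$
Then the minimizers $\Q_\va$ of \eqref{energy} in $B_1$ with trace $\Q_b$ have bounded energy. Every sequence $\va_n\to0^+$ has a subsequence along which they converge in $H^1$ to a map $\Q_0\in H^1(B_1,\cN)$, and every such $\Q_0$ has exactly one point defect in $B_{1/2}$.
\end{cor}

The density $F_0$ is given in \eqref{F0}. Its coefficients have higher degree in $\Q$ than those of \eqref{L1234}. We do not know whether \eqref{L1234} itself admits point defects when $L_2,L_3,L_4$ are large. Nor do we exclude defects other than $h$ in the whole range $0<\ga<1/3$.

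\subsection{Main steps of the proof}
There are two main difficulties.
\begin{enumerate}
\item Theorem \ref{absence} must cover metrics that collapse, as happens when two eigenvalues of $\D$ approach each other. We do not use the second variation. We compare each cone with maps at a finite distance from it, and compute the change of energy exactly.
\item In Theorem \ref{existence} we have neither a degree nor a monotonicity formula. Closeness to $h$ at one scale does not obviously prevent a minimizer from looking like $h^b$ at a much smaller scale.
\end{enumerate}
The proof is organized in four steps.
\begin{enumerate}
\item[Step 1.] We show that the link of a tangent map for $W^\J$ is a branched cover of a great sphere. If its degree is at least two, a random splitting of the singularity lowers the energy.
\item[Step 2.] One explicit cone remains. We resolve its singularity and find that the change of energy is a positive multiple of the difference of the two sides of \eqref{scal}.
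\item[Step 3.] Up to a null Lagrangian, $W_\ga$ depends only on the symmetric part of $\G$, which vanishes for $h$. This gives the threshold $\ga=1/3$.
\item[Step 4.] For $\ga>1/3$, we solve the linearized equation at $h$ and deduce a Liouville theorem for entire minimizers close to $h$. It allows us to follow the defect through all scales.
\end{enumerate}

\subsection{Notations}
\begin{itemize}
\item $C$ is a positive constant whose value may vary. $B_r(x)$ is an open ball in $\R^3$, and $B_r=B_r(0)$. We write $r=|x|$ and $\hat x=x/|x|$ when no confusion can arise.
\item $e_1,e_2,e_3$ is the standard basis. For imaginary quaternions, $ab=-a\cdot b+a\times b$.
\item $[a]$ is the matrix of $x\mapsto a\times x$. For a vector field $\xi$, the columns of $\na\xi$ are $\pa_k\xi$.
\item $\fS(u):=\sym\G(u)$, and $\fS^\circ$ is the traceless part of $\fS$. Note that $|\G(u)|=|\na u|$.
\item $\chi$ is a fixed smooth radial function with $0\leq\chi\leq1$, $\chi=1$ on $B_1$, and $\chi=0$ outside $B_2$. We set $\chi_R:=\chi(\cdot/R)$.
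\item $h_{a,q}(x):=h(x-a)\,q$ for $a\in\R^3$ and $q\in\Ss^3$.
\item $\na_S$ and $\Delta_S$ are the gradient and the Laplacian of the round $\Ss^2$.
\end{itemize}

\section{Preliminaries}

\subsection{Some properties of the covering of \texorpdfstring{$\cN$}{N}}
Differentiating $\RR_ux=ux\bar u$ gives $\pa_k\RR_u=2[\G_k]\RR_u$. Hence, for $\Q=\Pi(u)$,
\begin{equation}\label{dQ}
\pa_k\Q=2([\G_k]\Q-\Q[\G_k]),\qquad\pa_k\n_i=2\G_k\times\n_i.
\end{equation}
The second formula yields $\sum_i|\na\n_i|^2=8|\G|^2$ and $\n_i\cdot\curl\n_i=2(\n_i\cdot\G\n_i-\tr\G)$. This proves the equality in \eqref{Wgamma}.

\begin{lem}\label{lift}
The following properties hold.
\begin{enumerate}
\item If $F=\frac12|\na\Q|^2$, then $W_F=W^\J$ with
$$
\J=4\diag\{(\lda_2-\lda_3)^2,(\lda_3-\lda_1)^2,(\lda_1-\lda_2)^2\},
$$
and equality holds in \eqref{scal}.
\item Every $\Q\in H^1(B,\cN)$ on a ball $B$ has the form $\Pi(u)$ with $u\in H^1(B,\Ss^3)$. If $\Q=\Pi(g)$ on $\pa B$ with $g\in H^{1/2}(\pa B,\Ss^3)$, one can take $u=g$ on $\pa B$. The map $\Q$ minimizes $\int_BF$ among $\cN$-valued maps if and only if $u$ is a minimizer for $W_F$, and the two maps have the same point defects.
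\end{enumerate}
\end{lem}
\begin{proof}
Let $\{a,b,c\}=\{1,2,3\}$. By \eqref{dQ}, in the basis $(\n_i)$ the matrix $\pa_k\Q$ has zero diagonal, and its $(b,c)$ entry is $\pm2(\lda_b-\lda_c)\K_k\cdot e_a$. This gives $\J$. With $s_a=\sqrt{J_a}$, the right side of \eqref{scal} minus the left side equals
$$
(s_1+s_2+s_3)(-s_1+s_2+s_3)(s_1-s_2+s_3)(s_1+s_2-s_3).
$$
It vanishes, because the largest gap between three numbers is the sum of the other two.

The existence of an $H^1$ lift on a simply connected domain is \cite[Theorem 1]{BC07}. The map $\bar ug$ belongs to $H^{1/2}(\pa B)$ and takes values in the finite set $Q_8$, so it is constant \cite[Appendix B]{BBM00}. We multiply $u$ on the right by this constant. In the same way every competitor for $\Q$ lifts to a competitor for $u$, which gives the statement on minimizers. Finally, $\Pi$ is a local diffeomorphism, and two $H^1$ lifts on a ball differ by a constant factor.
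\end{proof}

\subsection{Compactness and partial regularity of minimizers}
The next lemma is due to Hardt, Kinderlehrer, and Lin \cite{HKL86,HKL88} and Luckhaus \cite{L88}. Since we need it uniformly in $W$, we recall the proof in Appendix \ref{appendix}.

\begin{lem}\label{basic}
Let $\Lambda\geq1$, and consider Frank densities with $\|W\|\leq\Lambda$ and $W\geq\Lambda^{-1}|\G|^2$. There exist $C,\va_0>0$, depending only on $\Lambda$, such that the following properties hold.
\begin{enumerate}
\item A local minimizer $u$ in $B_{2r}$ satisfies $\int_{B_r}|\na u|^2\leq Cr$.
\item A local minimizer $u$ in $B_r$ with $\int_{B_r}|\na u|^2\leq\va_0r$ is smooth in $B_{r/2}$, and $\|u(r\,\cdot)\|_{C^{1,1/2}(B_{1/2})}\leq C$.
\item Let $\|W_n-W\|\to0$, and let $u_n$ be local minimizers for $W_n$ in $\om$. A subsequence converges strongly in $H^1_\loc(\om)$ to a local minimizer $u$ for $W$. On a compact set containing no point defect of $u$, the maps $u_n$ are eventually smooth and converge in $C^1$.
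\end{enumerate}
\end{lem}

\subsection{A null Lagrangian}
For $u\in H^1(\om,\Ss^3)$, we have $\pa_ku=\G_ku$ and $\pa_k\bar u=-\bar u\G_k$. Therefore, in the sense of distributions,
\begin{equation}\label{flat}
\pa_k\G_l-\pa_l\G_k=\pa_lu\,\pa_k\bar u-\pa_ku\,\pa_l\bar u=2\G_k\times\G_l.
\end{equation}
The following identity adapts Lin's proof \cite{L87} of the minimality of $x/|x|$ among $\Ss^2$-valued maps; see also \cite{H87}.

\begin{lem}\label{null}
Define
$$
V_\ga(\fS):=2|\fS^\circ|^2+\Big(\ga-\frac13\Big)(\tr\fS)^2.
$$
For $u\in H^1(B,\Ss^3)$, the integral $\int_B(W_\ga(\G(u))-V_\ga(\fS(u)))\ud x$ depends only on the trace of $u$.
\end{lem}
\begin{proof}
Since $|\G|^2+\tr(\G^2)=2|\fS|^2=2|\fS^\circ|^2+\frac23(\tr\G)^2$, we have
$$
W_\ga-V_\ga=(\tr\G)^2-\tr(\G^2)=\sum_{k,l}(\G_k\times\G_l)\cdot(e_k\times e_l).
$$
By \eqref{flat}, this is a linear combination, with constant coefficients, of the $2\times2$ minors of $\na u$. The integral of such a minor depends only on the trace.
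\end{proof}

\section{Minimizers in the one-constant regime}

In this section we prove Theorem \ref{absence}. Its core is the following statement.

\begin{prop}\label{nocone}
Assume \eqref{scal}. Every $0$-homogeneous local minimizer for $W^\J$ in $\R^3$ that is smooth outside the origin is constant.
\end{prop}

Under the variation $ue^{t\zeta}$, the derivative of $\K_k$ at $t=0$ is $\pa_k\zeta+2\K_k\times\zeta$. Hence the harmonic map equation for $W^\J$ is
\begin{equation}\label{EL}
\J\sum_k\pa_k\K_k=2\sum_k\J\K_k\times\K_k.
\end{equation}
The same equation holds for maps from a surface, in conformal coordinates. We set $\M:=\J^{1/2}$, and we will use the identity $\M(\M a\times\M b)=(\det\M)\,a\times b$.

\subsection{Harmonic two-spheres}
Great spheres are minimal for every left-invariant metric \cite{AMN21}, and immersed minimal spheres are unique up to isometry \cite{MMPR22,GM20}. We must allow branch points, so we give a direct proof by Hopf's method.

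\begin{lem}\label{sphere}
Let $u:\Ss^2\to\Ss^3$ be smooth, non-constant, and harmonic for $W^\J$. After multiplication on the left by a constant,
$$
u=\M\phi/|\M\phi|,
$$
where $\phi:\Ss^2\to\Ss^2$ is holomorphic or antiholomorphic. Moreover, for any map $w$ into $\Ss^2$, the density $W^\J$ of the map $\M w/|\M w|$ equals $\omega(w)|\na w|^2$, where
\begin{equation}\label{omega}
\omega(y):=\frac{\det\J}{(y\cdot\J y)^2}=\omega(-y).
\end{equation}
\end{lem}
\begin{proof}
The map $u$ is real analytic. It is weakly conformal, since its Hopf differential is holomorphic on $\Ss^2$. We regard $u$ as $\R^4$-valued and work in a conformal coordinate $z$. From $\pa_ku=u\K_k$ we get
\begin{equation}\label{lap}
\Delta u=u\,(\pa_1\K_1+\pa_2\K_2-|\K_1|^2-|\K_2|^2).
\end{equation}
By \eqref{EL}, $|\Delta u|\leq C|\na u|^2$. So the first non-constant term in the Taylor series of $u$ at any point $z=0$ is a harmonic polynomial. For some $m\geq0$ and $c\in\mathbb C^4\setminus\{0\}$, it follows that
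\begin{equation}\label{branch}
u_z=cz^m+O(|z|^{m+1}),\qquad u_{zz}=\frac mz\,u_z+O(|u_z|).
\end{equation}
In particular, there are finitely many branch points.

Away from them, $\K_1$ and $\K_2$ are orthogonal and have the same length $\ell$ for the inner product $a\cdot\J b$. Let $n$ be a unit normal to them for this inner product. Then $\sum_k\K_k\otimes\K_k=\ell^2(\J^{-1}-n\otimes n)$, and so $\sum_k\J\K_k\times\K_k=-\ell^2\J n\times n$. By \eqref{EL}, $n\cdot\J\sum_k\pa_k\K_k=0$, which means that $\sum_k\pa_k\K_k$ is a combination of $\K_1$ and $\K_2$.

Let $\nu\in\R^4$ be the oriented Euclidean unit normal to $u,\pa_1u,\pa_2u$. By \eqref{lap} we can write
$$
u_{z\bar z}=a_0u+a_1u_z+\bar a_1u_{\bar z},\qquad u_{zz}=b_0u+b_1u_z+b_2u_{\bar z}+\beta\nu.
$$
By conformality, $\pa_1u$ and $\pa_2u$ have comparable Euclidean lengths and are uniformly transversal. With \eqref{branch}, this shows that $a_1$ and $b_2$ are bounded near the branch points, and that $\beta=O(|u_z|)$. Thus $\beta\,\mathrm dz^2$ extends to a continuous quadratic differential on $\Ss^2$.

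For the complex bilinear dot product, $\nu_{\bar z}$ is orthogonal to $u$, $\nu$, and $u_z$, while $\nu_{\bar z}\cdot u_{\bar z}=-\bar\beta$. Hence
$$
\beta_{\bar z}=\nu_{\bar z}\cdot u_{zz}+\nu\cdot(u_{z\bar z})_z=-b_2\bar\beta+a_1\beta.
$$
As $\beta$ is bounded, this holds across the branch points in the sense of distributions. So $\beta_{\bar z}=k\beta$ with $k\in L^\infty_\loc$. Locally we solve $s_{\bar z}=k$ with $s$ continuous, and then $e^{-s}\beta$ is holomorphic. Therefore either $\beta\equiv0$, or the zeros of $\beta$ are isolated and have positive index. The indices of a quadratic differential on $\Ss^2$ add up to $-4$, so $\beta\equiv0$. It follows that $\nu$ is constant.

Left multiplication by $\bar\nu$ preserves $\K$ and makes $u$ imaginary. Thus $u=\M\phi/|\M\phi|$ with $\phi$ real analytic. For any map of the form $\M w/|\M w|$,
$$
\M\K_k=-\frac{\M(\M w\times\M\pa_kw)}{|\M w|^2}=-\det\M\,\frac{w\times\pa_kw}{w\cdot\J w}.
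$$
So $y\mapsto\M y/|\M y|$ is conformal with factor $\omega$, which proves the last assertion. It also shows that $\phi$ is weakly conformal, that is, $\phi_z\overline{\phi_{\bar z}}=0$ in local coordinates. By analyticity one of the two factors vanishes identically.
\end{proof}

\subsection{Splitting of multiple covers}
For a constant weight, the next lemma is a theorem of Brezis, Coron, and Lieb \cite{BCL86}, from whom we take the idea of splitting the singularity. Our competitor is different, and it uses the evenness of \eqref{omega}.

\begin{lem}\label{split}
Let $\phi:\Ss^2\to\Ss^2$ be holomorphic of degree $d\geq2$. Then $\phi(\hat x)$ is not a local minimizer of $\int\omega(w)|\na w|^2\ud x$ among maps from $\R^3$ to $\Ss^2$.
\end{lem}

We first prove the inequality that gives the sign. For functions on $\Ss^2$, set
$$
\cB(A,A'):=\int_{\Ss^2}(AA'+4\na_SA\cdot\na_SA').
$$

\begin{lem}\label{positive}
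Let $d\geq2$, let $a_1^\pm,\dots,a_d^\pm$ be $2d$ distinct points of $\Ss^2$, and let $A_\pm(x):=\prod_{i=1}^d(1-a_i^\pm\cdot x)^{-1/(2d)}$. Then $\cB(A_+,A_-)>0$.
\end{lem}
\begin{proof}
For $|a|<1$ let $k_a(x):=(1-a\cdot x)^{-1/2}$. Write $a=2s\hat a/(1+s^2)$ with $0\leq s<1$ and $|\hat a|=1$. In terms of Legendre polynomials,
$$
k_a(x)=\frac{\sqrt{1+s^2}}{|x-s\hat a|}=\sqrt{1+s^2}\sum_{j\geq0}s^jP_j(\hat a\cdot x).
$$
The operator $1-4\Delta_S$ acts on harmonics of degree $j$ as $(2j+1)^2$. If $b$ corresponds to $t$ and $\hat b$ in the same way, we obtain
\begin{equation}\label{poisson}
\frac{\cB(k_a,k_b)}{4\pi\sqrt{(1+s^2)(1+t^2)}}=\sum_{j\geq0}(2j+1)(st)^jP_j(\hat a\cdot\hat b)=\frac{1-s^2t^2}{|\hat a-st\hat b|^3}>0.
\end{equation}

Let $\sigma$ be the probability measure on the simplex $\{t_i>0,\ \sum_it_i=1\}$ with density proportional to $\prod_it_i^{1/(2d)-1}$. The Dirichlet-Feynman formula states that
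$$
\prod_{i=1}^dy_i^{-1/(2d)}=\int\Big(\sum_it_iy_i\Big)^{-1/2}\ud\sigma(t)\qquad\text{for }y_i>0.
$$
For $1/2<\rho<1$, define $A_\pm^\rho$ by replacing $a_i^\pm$ with $\rho a_i^\pm$, and put $a^\pm(t):=\sum_it_ia_i^\pm$. Then
$$
\cB(A_+^\rho,A_-^\rho)=\iint\cB(k_{\rho a^+(t)},k_{\rho a^-(t')})\ud\sigma(t)\ud\sigma(t').
$$
Let $\rho\to1$. The integrand on the left is bounded by $C\sum_{i,\pm}|x-a_i^\pm|^{-1-1/d}$, so the left side tends to $\cB(A_+,A_-)$. Since $d\geq2$ and the points are distinct, $|a^\pm(t)|<1$. By \eqref{poisson} and Fatou's lemma, the limit is positive.
\end{proof}

\begin{proof}[Proof of Lemma \ref{split}]
We divide the proof into three steps.\smallskip

\noindent\textbf{\underline{Step 1.} The competitors.} Since $\int_{\Ss^2}\frac12|\na_S\phi|^2=4\pi d$, there is a smooth $H>0$ on $\Ss^2$ with $\Delta_S\log H=\frac12|\na_S\phi|^2-d$. Define
$$
\Phi(x):=|x|^dH(\hat x)\phi(\hat x),\qquad w_{v,R}:=\frac{\Phi+\chi_Rv}{|\Phi+\chi_Rv|},
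$$
where $v\in B_1$ and $R$ is large. By Sard's theorem, for a.e. $v$ the map $\Phi+v$ has finitely many zeros, all non-degenerate. For such $v$, $w_{v,R}$ belongs to $H^1(B_{2R},\Ss^2)$ and has trace $\phi(\hat x)$. In $B_{2R}\setminus B_R$, the maps $w_{v,R}$ and $\phi(\hat x)$ differ by $O(R^{-d})$, and their gradients by $O(R^{-d-1})$. So their energies there differ by $O(R^{1-d})$, uniformly in $v$.

The energy of $\phi(\hat x)$ in $B_R$ is $2dR\int_{\Ss^2}\omega$. Let $\mu$ be a smooth radial probability density supported in $B_1$, and set $w_v:=(\Phi+v)/|\Phi+v|$. It is enough to prove that
\begin{equation}\label{goal}
\limsup_{R\to\infty}\Big(\int\mu(v)\int_{B_R}\omega(w_v)|\na w_v|^2\ud x\ud v-2dR\int_{\Ss^2}\omega\Big)<0.
\end{equation}

For $c\in\Ss^2$, let $Z_c:=\Phi-(c\cdot\Phi)c$. If $\Phi(x)+v=tc$ with $t>0$, then $|\na w_v(x)|^2=|\na Z_c(x)|^2/t^2$. For fixed $x$, we use $(t,c)$ as polar coordinates for $v$. As $\omega(c)$ and $Z_c$ are even in $c$, we get
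\begin{equation}\label{average}
\int\mu(v)\,\omega(w_v)|\na w_v|^2\ud v=\frac12\int_{\Ss^2}\omega(c)\,m(|Z_c|)|\na Z_c|^2\ud c,
\end{equation}
where $m(s):=\int_\R\mu(se_1+te_3)\ud t$. Note that $\int_0^\infty s\,m(s)\ud s=1/(2\pi)$.\smallskip

\noindent\textbf{\underline{Step 2.} The contribution of one direction.} Fix $c$ such that $\pm c$ are regular values of $\phi$, and write $Z=Z_c$ and $\phi^{-1}(\pm c)=\{a_1^\pm,\dots,a_d^\pm\}$. On $\Ss^2$ we have
$$
\Delta_S\log(1-a\cdot x)=4\pi\delta_a-1,\qquad\Delta_S\log(1\mp c\cdot\phi)=4\pi\sum_i\delta_{a_i^\pm}-\frac12|\na_S\phi|^2.
$$
By the choice of $H$ and homogeneity, it follows that
\begin{equation}\label{alpha}
\alpha_\pm:=\log(|\Phi|\mp c\cdot\Phi)=\sum_{i=1}^d\log(|x|-a_i^\pm\cdot x)+\mathrm{const}.
\end{equation}
Let $\psi:=\log|Z|=\frac12(\alpha_++\alpha_-)$. By \eqref{alpha}, $\Delta\psi$ is $2\pi$ times the length measure on the $2d$ rays through the points $a_i^\pm$.

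The map $e^{-\alpha_+}Z$ is the stereographic projection of $\phi(\hat x)$ from $c$, and the logarithm of its modulus is $\frac12(\alpha_--\alpha_+)$. By conformality, $|\na\arg Z|=\frac12|\na(\alpha_+-\alpha_-)|$. Therefore
\begin{equation}\label{gradZ}
|\na Z|^2=|Z|^2(|\na\psi|^2+|\na\arg Z|^2)=|Z|^2(2|\na\psi|^2-\na\alpha_+\cdot\na\alpha_-).
\end{equation}
Let $\widetilde m(s):=\int_s^\infty t\,m(t)\ud t\geq0$. Since $Z=0$ on the rays and $\pa_r\psi=d/r$, Green's formula gives
$$
\int_{B_R}m(|Z|)|Z|^2|\na\psi|^2=-\int_{B_R}\na\widetilde m(|Z|)\cdot\na\psi=2dR-\frac dR\int_{\pa B_R}\widetilde m(|Z|)\leq2dR.
$$
Together with \eqref{gradZ}, this yields
\begin{equation}\label{IR}
\int_{B_R}m(|Z|)|\na Z|^2\leq4dR-I_R(c),\qquad I_R(c):=\int_{B_R}m(|Z|)|Z|^2\,\na\alpha_+\cdot\na\alpha_-.
\end{equation}

\noindent\textbf{\underline{Step 3.} The limit $R\to\infty$.} We have $\na\alpha_+\cdot\na\alpha_-=r^{-2}(d^2+\na_S\alpha_+\cdot\na_S\alpha_-)$. Moreover, $\int_0^\infty m(r^ds)r^{2d}s^2\ud r=m_0s^{-1/d}$ for a constant $m_0>0$. Hence, with $A_\pm:=e^{-\alpha_\pm/(2d)}$ on $\Ss^2$,
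$$
I_R(c)\to m_0\int_{\Ss^2}|Z|^{-1/d}(d^2+\na_S\alpha_+\cdot\na_S\alpha_-)=m_0d^2\,\cB(A_+,A_-).
$$
To justify the limit, observe that on $\Ss^2$ we have $|Z|=H|c\times\phi|$ and $|\na_S\alpha_\pm|\leq C/|c\mp\phi|$. So the integrand is bounded by $C|c\times\phi(x)|^{-1-1/d}$, which is integrable on $\Ss^2\times\Ss^2$. This bound also allows us to integrate the limit in $c$. By \eqref{alpha} and Lemma \ref{positive}, $\cB(A_+,A_-)>0$. Now \eqref{goal} follows from \eqref{average} and \eqref{IR}.
\end{proof}

\subsection{The cone of degree one}

\begin{lem}\label{degone}
Assume \eqref{scal}. Then $u_0:=\M x/|\M x|$ is not a local minimizer for $W^\J$ in $\R^3$.
\end{lem}
\begin{proof}
For a radial function $b$, let $u_b:=(b+\M x)/|b+\M x|$. Its strain is
\begin{equation}\label{Kb}
\K_k(u_b)=\frac{b\,\M e_k-(\pa_kb)\M x-\M x\times\M e_k}{b^2+x\cdot\J x}.
\end{equation}
We multiply by $\M$ and take the square. The mixed terms vanish, because $\J e_k\cdot(x\times e_k)=0$ and $x\times\na b=0$. Thus the energy density of $u_b$ is
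$$
e(u_b)=\frac{|b\J-\J x\otimes\na b|^2+2(\det\J)|x|^2}{(b^2+x\cdot\J x)^2}.
$$
For $b=1$ and for $b=\chi_R$, we have $|e(u_b)-e(u_0)|\leq C|x|^{-4}$ outside $B_1$. Hence
\begin{equation}\label{cutoff}
\int_{B_{2R}}(e(u_{\chi_R})-e(u_0))\ud x=\int_{\R^3}(e(u_1)-e(u_0))\ud x+O(R^{-1}).
\end{equation}
Put $y=\M x$ and $\sigma_2:=J_1J_2+J_2J_3+J_3J_1$. The mean of $(\det\J)|x|^2$ over the sphere $|y|=t$ is $\sigma_2t^2/3$. Therefore
\begin{align*}
\int_{\R^3}(e(u_1)-e(u_0))\ud x&=\frac{4\pi}{\det\M}\int_0^\infty\frac{(\tr\J^2)\,t^2-\frac23\sigma_2(1+2t^2)}{(1+t^2)^2}\ud t\\
&=\frac{\pi^2}{\det\M}(\tr\J^2-2\sigma_2)\leq0.
\end{align*}

To cover the case of equality, we show that $u_1$ is not harmonic. After a cyclic relabeling, $J_1$ is the largest eigenvalue. At the point where $\M x=te_1$, formula \eqref{Kb} gives
$$
\sum_k\pa_k\K_k=-2tJ_1e_1+O(t^2),\qquad\sum_k\J\K_k\times\K_k=-t(J_2-J_3)^2e_1+O(t^2).
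$$
Since $J_1>|J_2-J_3|$, equation \eqref{EL} fails for small $t\neq0$. So a compactly supported modification of $u_1$ lowers its energy by some $\kappa>0$. For large $R$, the same modification applies to $u_{\chi_R}$, which equals $u_0$ on $\pa B_{2R}$. By \eqref{cutoff}, the resulting map has less energy than $u_0$ in $B_{2R}$ once $R$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nocone}]
Suppose that $u$ is such a minimizer and is not constant. Its restriction to $\Ss^2$ is harmonic. The density $W^\J$ is invariant under left multiplication and under orthogonal changes of the variable $x$. By Lemma \ref{sphere}, we may assume that $u=\M\phi/|\M\phi|$ with $\phi$ holomorphic, and then $\phi(\hat x)$ locally minimizes $\int\omega(w)|\na w|^2$. By Lemma \ref{split}, $\phi$ is a M\"obius transformation.

As in \cite{BCL86}, we use the inner variations generated by $\chi e_k$. Since $\pa_ru=0$, they give $\int_{\Ss^2}x\,\omega(\phi)|\na_S\phi|^2=0$, that is,
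$$
\int_{\Ss^2}\phi^{-1}(y)\,\omega(y)\ud y=0.
$$
Write $\phi^{-1}=\RR\circ T$, where $\RR$ is a rotation and $T$ is a conformal dilation toward a pole $e$. If $T$ is not the identity, then $T(y)\cdot e>y\cdot e$ for $y\neq\pm e$. This is impossible, since $\int y\,\omega(y)\ud y=0$. So $\phi$ is a rotation, and $u=u_0$ after rotating $x$. This contradicts Lemma \ref{degone}.
\end{proof}

\subsection{Proofs of Theorem \ref{absence} and Corollary \ref{absenceLdG}}

\begin{proof}[Proof of Theorem \ref{absence}]
By Schoen and Uhlenbeck \cite{SU82}, at a singular point of a minimizing harmonic map in dimension three, a sequence of rescalings converges to a non-constant $0$-homogeneous map that is smooth outside the origin. The limit is a local minimizer by Lemma \ref{basic}. So Proposition \ref{nocone} shows that all local minimizers for $W^\J$ are smooth.

By scaling, it remains to find $\delta$ and $C$ such that, if $\|W-W^\J\|<\delta$, every local minimizer in $B_1$ is smooth near $0$ and satisfies $|\na u(0)|\leq C$. Otherwise there are $W_n\to W^\J$ and local minimizers $u_n$ that have a point defect at $0$ or satisfy $|\na u_n(0)|>n$. A subsequence converges to a local minimizer for $W^\J$, which is smooth. This contradicts the last assertion of Lemma \ref{basic}.
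\end{proof}

\begin{proof}[Proof of Corollary \ref{absenceLdG}]
For the first part, we lift $\Q_0$ on balls in $\om\setminus\cS_{\mathrm{line}}$ and apply Lemma \ref{lift} and Theorem \ref{absence}. The uniform convergence then follows from the theorem of \cite{CFW26} recalled in the introduction. For the second part, $\|L_1^{-1}W_F-W^\J\|\leq C\delta$, and Theorem \ref{absence} applies again.
\end{proof}

\section{Minimality of the biaxial hedgehog}

For a function $b$, the map $u=(b+x)/|b+x|$ satisfies
\begin{equation}\label{Gb}
\G_k(u)=\frac{b\,e_k-(\pa_kb)\,x+x\times e_k}{b^2+|x|^2}.
\end{equation}
Right multiplication by a constant does not change $\G$. Hence, for constant $b$,
\begin{equation}\label{Gh}
\G(h_{a,q})=\frac{[x-a]}{|x-a|^2},\qquad\fS(h_{a,q})=0,\qquad\fS(h^b)=\frac{b\,\I}{b^2+|x|^2}.
\end{equation}
The converse of the second formula is an analogue of Liouville's theorem on conformal maps.

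\begin{lem}\label{rigid}
Let $U$ be a ball or $\R^3$. If $u\in H^1_\loc(U,\Ss^3)$ and $\fS(u)=0$, then $u$ is constant or $u=h_{a,q}$ for some $a\in\R^3$ and $q\in\Ss^3$.
\end{lem}
\begin{proof}
Write $\G(u)=[v]$ with $v\in L^2_\loc$. For a cyclic permutation $(k,l,m)$ of $(1,2,3)$, equation \eqref{flat} reads $(\dv v)e_m-\na v_m=2v_mv$. Taking the trace gives $\dv v=|v|^2$, so
\begin{equation}\label{riccati}
\na v=|v|^2\I-2v\otimes v.
\end{equation}
In particular $v\in W^{1,1}_\loc$. By the chain rule, the maps $y_t:=v/(|v|^2+t)$, $t>0$, are Lipschitz with a common constant.

If $v=0$ a.e., then $u$ is constant. Otherwise $y_t$ converges, as $t\to0^+$, to a Lipschitz map $y$ that equals $v/|v|^2$ on $E:=\{v\neq0\}$ and vanishes a.e. elsewhere. By \eqref{riccati}, $\na y=\mathbf 1_E\,\I$ a.e. Thus each component $y_k$ depends only on $x_k$, which forces $\mathbf 1_E$ to be constant. So $y=x-a$ and $\G(u)=\G(h_{a,1})$. Finally, $\pa_k(\bar h_{a,1}u)=\bar h_{a,1}(\G_k(u)-\G_k(h_{a,1}))u=0$.
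\end{proof}

\begin{proof}[Proof of Theorem \ref{existence} (1)--(3)]
By Lemma \ref{null}, the minimizers for $W_\ga$ are those of $\int V_\ga(\fS(u))$. For $\ga\geq1/3$ we have $V_\ga\geq0$, so $h$ is a minimizer by \eqref{Gh}. For $\ga=1/3$, the same holds for $h^b$, since $\fS^\circ(h^b)=0$.

Let $\ga>1/3$. Any minimizer with trace $h$ has $\fS=0$, so it equals some $h_{a,q}$ by Lemma \ref{rigid}. Comparing tangential derivatives on $\pa B_1$ and using \eqref{Gh}, we find $(x-a)/|x-a|^2=x$ there. Hence $a=0$ and $q=1$.

Let $\ga<1/3$, and take $u=(\chi_R+x)/|\chi_R+x|$. By \eqref{Gb}, $|\fS(u)|\leq CR^{-2}$ in $B_{2R}\setminus B_R$. Therefore
$$
\int_{B_{2R}}V_\ga(\fS(u))\ud x=9\Big(\ga-\frac13\Big)\int_{B_R}\frac{\mathrm dx}{(1+|x|^2)^2}+O(R^{-1})<0
$$
for large $R$. So $h$ is not a minimizer in $B_{2R}$, and by scaling it is not one in $B_1$.
\end{proof}

\begin{rem}
Each twist $\n_i\cdot\curl\n_i$ vanishes for $h$. By the Cauchy inequality and \eqref{Wgamma}, $h$ is therefore also the unique minimizer for $\sum_i(|\na\n_i|^2+k(\n_i\cdot\curl\n_i)^2)$ when $k>1/2$. This is a sum of three Oseen-Frank densities with $K_1=K_3$ and $K_2>\frac32K_1$.
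\end{rem}

\section{Persistence of the point defect}

Throughout this section $\ga>1/3$. The main step is the following Liouville theorem. We measure the distance to a hedgehog by
$$
\varrho(u;x,r):=\min_{q\in\Ss^3}\|u(x+r\,\cdot)-hq\|_{L^2(B_1)}.
$$

\begin{prop}\label{liouville}
There exists $\eta_*=\eta_*(\ga)>0$ with the following property. If $u$ is a local minimizer for $W_\ga$ in $\R^3$ and $\varrho(u;0,R)\leq\eta_*$ for all $R\geq1$, then $u=h_{a,q}$ for some $a$ and $q$.
\end{prop}

We prove it by blowing up at an integrable cone, in the manner of Allard and Almgren \cite{AA81}. The integral of $|\fS|^2$ plays the role of the excess.

\subsection{The linearized equation}
For $\xi$ with values in $\R^3$, we have $\G_k(e^\xi u)=(\pa_ke^\xi)e^{-\xi}+e^\xi\G_k(u)e^{-\xi}$. Where $\na u$ is bounded and $|\xi|\leq1$, this gives
\begin{equation}\label{expand}
\G_k(e^\xi u)=\G_k(u)+\pa_k\xi+2\xi\times\G_k(u)+O\big(|\xi|(|\xi|+|\na\xi|)\big).
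\end{equation}
So the Euler-Lagrange equation for $W_\ga$ is
\begin{equation}\label{ELgamma}
\int\Big(\G:\na\zeta+\ga(\tr\G)\Big(\dv\zeta+2\sum_k(\zeta\times\G_k)\cdot e_k\Big)\Big)\ud x=0
\end{equation}
for all test fields $\zeta$. At $u=h$, the linear term in \eqref{expand} and its symmetric part are
$$
\cD\xi:=\na\xi+\frac2{r^2}\big(x\otimes\xi-(x\cdot\xi)\I\big),\qquad\cE\xi:=\sym\cD\xi.
$$
Since $\tr\G(h)=0$, the linearization of \eqref{ELgamma} at $h$ is
\begin{equation}\label{jacobi}
\int\big(\cD\xi:\na\zeta+\ga(\tr\cD\xi)(\tr\cD\zeta)\big)\ud x=0.
\end{equation}
We call its $H^1_\loc$ solutions on open subsets of $\R^3\setminus\{0\}$ Jacobi fields.

Differentiating $h_{a,q}\bar h$ in the parameters at $(0,1)$, we obtain the six-dimensional space
$$
\mathcal K:=\{r^{-2}a\times x+2(b\cdot\hat x)\hat x-b:a,b\in\R^3\}.
$$
Its elements are Jacobi fields and satisfy $\cE\xi=0$. On the other hand, $\cE\xi=0$ is the Killing equation for the field $r^2\xi$ and the flat metric $r^{-4}|\mathrm dx|^2$. Hence $\mathcal K$ is the whole kernel of $\cE$ on any annulus centered at the origin.

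\begin{lem}\label{linear}
Let $\xi$ be a Jacobi field on $\R^3\setminus\{0\}$ such that
\begin{equation}\label{growth}
\int_{B_R}|\cE\xi|^2\ud x\leq R\qquad\text{for all }R\geq1.
\end{equation}
Then $\cE\xi=r^{-1}\sym(\hat x\otimes(a\times\hat x))$ for some $a\in\R^3$.
\end{lem}
\begin{proof}
We use $\pa_k(\xi h)=(\pa_k\xi+\xi\G_k(h))h$ and $\sum_k\pa_k\G_k(h)=0$. An integration by parts shows that \eqref{jacobi} is the Euler-Lagrange equation of the quadratic form
\begin{equation}\label{form}
\int\Big(|\na(\xi h)|^2-\frac{2|\xi|^2}{r^2}+\ga\Big(\dv\xi-\frac{4x\cdot\xi}{r^2}\Big)^2\Big)\ud x.
\end{equation}
Let $\xi^{(j)}$ be the component of degree $j$ in the expansion of $\xi$ in vector spherical harmonics. The operator $\cE$ and the equation commute with rotations. So $\xi^{(j)}$ is a Jacobi field, and $\cE\xi^{(j)}$ is the corresponding orthogonal component of $\cE\xi$. In particular, $\xi^{(j)}$ satisfies \eqref{growth}.

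Let $t=\log r$ and $\mu=j(j+1)$. The field $\xi^{(j)}$ is a sum, over an orthonormal basis of spherical harmonics $Y$ of degree $j$, of fields
$$
f(t)Y\hat x+\mu^{-1/2}\big(g(t)\na_SY+k(t)\,\hat x\times\na_SY\big),
$$
where $g$ and $k$ are absent for $j=0$. Different $Y$ do not interact in \eqref{form}. Note that $\xi h=-\xi\cdot\hat x+\xi\times\hat x$. Also, the $\R^3$-valued maps $X=\na_SY$ and $X=\hat x\times\na_SY$ satisfy $\int_{\Ss^2}|\na_SX|^2=\mu\int_{\Ss^2}|X|^2$. So for one harmonic $Y$, the form \eqref{form} equals
$$
\int\big(f'^2+g'^2+k'^2+(\mu-2)(f^2+g^2+k^2)+\ga p^2\big)e^t\ud t,\qquad p:=f'-2f-\sqrt\mu\,g.
$$
With $\cL:=-\pa_t^2-\pa_t+\mu-2$, the equations are
\begin{equation}\label{ode}
\cL f=\ga(p'+3p),\qquad\cL g=\ga\sqrt\mu\,p,\qquad\cL k=0.
\end{equation}
They imply $\cL p=\ga(p''+p'-6p-\mu p)=-\ga(\cL p+8p)$, that is,
$$
p''+p'=\Big(\mu+\frac{6\ga-2}{1+\ga}\Big)p.
$$
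The coefficient is positive for every $j\geq0$, because $\ga>1/3$. Hence $p=c_+r^\nu+c_-r^{-1-\nu}$ with $\nu>0$. Since $p/r$ is the coefficient of $Y$ in $\tr\cE\xi$, \eqref{growth} gives $\int_0^Rp^2\ud r\leq3R$ for $R\geq1$. So $p=0$, and \eqref{ode} becomes $\cL f=\cL g=\cL k=0$.

For $j=0$, we have $f'=2f$ and then $0=\cL f=-8f$. For $j\geq1$, we have $\xi^{(j)}=\xi_++\xi_-$, where $\xi_+$ and $\xi_-$ are homogeneous of degrees $\nu\geq0$ and $-1-\nu$, and $\nu(\nu+1)=\mu-2$. The field $\cE\xi_-$ is homogeneous of degree at most $-2$ and is square integrable near the origin, so it vanishes. If $j\geq2$, then $\nu>0$ and $\int_{B_R}|\cE\xi_+|^2$ is a multiple of $R^{1+2\nu}$, so $\cE\xi_+=0$ too.

There remains the part $\xi_+$ for $j=1$. It has constant coefficients, and $p=0$ means $g=-\sqrt2f$. Thus $\xi_+=2(b\cdot\hat x)\hat x-b+a\times\hat x$ for some $a,b\in\R^3$. The terms containing $b$ form an element of $\mathcal K$, and $\cE(a\times\hat x)=r^{-1}\sym(\hat x\otimes(a\times\hat x))$.
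\end{proof}

The remaining mode corresponds to a net force on the defect. We will exclude it by minimality. We also need a Korn inequality near $h$.

\begin{lem}\label{korn}
Let $A=\{r_1<|x|<r_2\}$ with $r_1>0$, and let $u_n\to h$ in $C^1(\overline A,\Ss^3)$. For large $n$ we can write $u_n=e^{\xi_n}h_n$ on $A$, where $h_n=h_{a_n,q_n}$, $(a_n,q_n)\to(0,1)$, $\xi_n\to0$ in $C^1(\overline A)$, and
\begin{gather}
\|\G(u_n)-\G(h_n)-\cD\xi_n\|_{L^2(A)}=o(1)\|\xi_n\|_{H^1(A)},\label{korn1}\\
\|\xi_n\|_{H^1(A)}\leq C(A)\|\fS(u_n)\|_{L^2(A)}.\label{korn2}
\end{gather}
\end{lem}
\begin{proof}
The derivative of $(a,q)\mapsto\log(h\,\bar h_{a,q})$ at $(0,1)$ is an isomorphism onto $\mathcal K$. By the implicit function theorem, we can choose $(a_n,q_n)\to(0,1)$ so that $\xi_n:=\log(u_n\bar h_n)$ is orthogonal to $\mathcal K$ in $L^2(A)$. Since $\G(h_n)\to\G(h)$ uniformly on $A$, \eqref{expand} gives \eqref{korn1}.

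The operator $\cE$ differs from the symmetric gradient by a term of order zero, and its kernel is $\mathcal K$. Korn's inequality and Rellich's theorem therefore give $\|\xi_n\|_{H^1(A)}\leq C\|\cE\xi_n\|_{L^2(A)}$. We take symmetric parts in \eqref{korn1} and use $\fS(h_n)=0$ to obtain \eqref{korn2}.
\end{proof}

\subsection{Proof of the Liouville theorem}

\begin{proof}[Proof of Proposition \ref{liouville}]
If $\eta_*$ is small, $u$ is not constant. By Lemma \ref{rigid}, it is enough to show that $\fS(u)=0$. Suppose that there are local minimizers $U_n$ with $\varrho(U_n;0,R)\leq1/n$ for all $R\geq1$ and
$$
m_n^2:=\sup_{R\geq1}\frac1R\int_{B_R}|\fS(U_n)|^2\ud x>0.
$$
The supremum is finite by Lemma \ref{basic}.\smallskip

\noindent\textbf{\underline{Step 1.} Normalization.} Choose $R_n\geq1$ at which at least half of the supremum is attained. Set $u_n:=U_n(R_n\cdot)$ and $\Sigma_n:=\fS(u_n)/m_n$. Then
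\begin{equation}\label{normal}
\int_{B_1}|\Sigma_n|^2\geq\frac12,\qquad\int_{B_R}|\Sigma_n|^2\leq R\quad\text{for }R\geq1.
\end{equation}
By Lemma \ref{basic}, a subsequence of $u_n$ converges in $H^1_\loc(\R^3)$. The limit has $\varrho(\cdot\,;0,R)=0$ for all $R\geq1$, so it equals $hq$ for some $q$. We multiply on the right by $\bar q$ and assume $q=1$. The convergence then holds in $C^1_\loc(\R^3\setminus\{0\})$, and $m_n\to0$ by \eqref{normal}. We may also assume that $\Sigma_n\rightharpoonup\Sigma$ in $L^2_\loc(\R^3)$.\smallskip

\noindent\textbf{\underline{Step 2.} The limit comes from a Jacobi field.} Apply Lemma \ref{korn} on an annulus $A$. The fields $\widetilde\xi_n:=\xi_n/m_n$ are bounded in $H^1(A)$, so a subsequence converges weakly to some $\xi$. By \eqref{korn1},
$$
\Gamma_n:=(\G(u_n)-\G(h_n))/m_n=\cD\widetilde\xi_n+o(1)\quad\text{in }L^2(A).
$$
As $\sym\Gamma_n=\Sigma_n$, we get $\Sigma=\cE\xi$ on $A$. Both $u_n$ and $h_n$ solve \eqref{ELgamma}, and $\tr\G(h_n)=0$. Subtracting the equations gives
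$$
\int_A\Big(\Gamma_n:\na\zeta+\ga(\tr\Gamma_n)\Big(\dv\zeta+2\sum_k(\zeta\times\G_k(u_n))\cdot e_k\Big)\Big)\ud x=0\qquad\text{for }\zeta\in H_0^1(A).
$$
Passing to the limit, we see that $\xi$ is a Jacobi field. Now take $\zeta=\varphi^2(\widetilde\xi_n-\xi)$ with $\varphi\in C_c^\infty(A)$. Since $\widetilde\xi_n\to\xi$ in $L^2(A)$, we obtain $\int\varphi^2W_\ga(\na\widetilde\xi_n-\na\xi)\to0$. Hence $\Sigma_n\to\Sigma$ strongly in $L^2_\loc(A)$.

We exhaust $\R^3\setminus\{0\}$ by annuli and take a diagonal subsequence. The fields $\xi$ on two nested annuli differ by an element of $\mathcal K$. After adding such elements, they define one Jacobi field on $\R^3\setminus\{0\}$ with $\cE\xi=\Sigma$. By \eqref{normal} and Lemma \ref{linear},
$$
\Sigma=r^{-1}\sym(\hat x\otimes(a\times\hat x))\qquad\text{for some }a\in\R^3.
$$

\noindent\textbf{\underline{Step 3.} The force vanishes.} By Lemma \ref{null}, $u_n$ minimizes $\int V_\ga(\fS)$ in $B_2$. The inner variation generated by $\chi a$ gives
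$$
\int DV_\ga(\fS(u_n)):(\G(u_n)a\otimes\na\chi)\ud x=\int V_\ga(\fS(u_n))\,a\cdot\na\chi\ud x=O(m_n^2).
$$
We divide by $m_n$ and pass to the limit. Since $\Sigma$ is traceless, $DV_\ga(\Sigma)=4\Sigma$. Also, $\G(h)a=\hat x\times a/r$ and $\Sigma\hat x=a\times\hat x/(2r)$. Thus
$$
0=-2\int\frac{\pa_r\chi}{r^2}|a\times\hat x|^2\ud x=2\int_{\Ss^2}|a\times\hat x|^2.
$$
So $a=0$, and $\Sigma_n\to0$ strongly in $L^2_\loc(\R^3\setminus\{0\})$.\smallskip

\noindent\textbf{\underline{Step 4.} No concentration at the origin.} Apply Lemma \ref{korn} on $A=B_2\setminus\overline{B_1}$. Define $v_n:=h_n$ in $B_1$ and $v_n:=e^{(1-\chi)\xi_n}h_n$ in $A$. Then $v_n=u_n$ on $\pa B_2$, and $\fS(v_n)=0$ in $B_1$. The form $V_\ga$ is positive definite. So minimality, \eqref{expand}, and \eqref{korn2} give
$$
\int_{B_1}|\fS(u_n)|^2\leq C\int_{B_2}V_\ga(\fS(v_n))\leq C\|\xi_n\|_{H^1(A)}^2\leq C\int_A|\fS(u_n)|^2=o(m_n^2).
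$$
This contradicts \eqref{normal}.
\end{proof}

\subsection{Following the defect through all scales}
We use two elementary facts. First, since $h\in H^1_\loc(\R^3)$, there is an absolute constant $C_1$ such that
\begin{equation}\label{shift}
\varrho(u;y,s)\leq C_1\Big(\varrho(u;x,r)+\frac{|x-y|}r\Big)\qquad\text{if }B_s(y)\subset B_r(x)\text{ and }s\geq\frac r4.
\end{equation}
Second, for each $\theta>0$ there is $\eta\in(0,\theta]$ such that
\begin{equation}\label{center}
\varrho(h_{a,q};0,1)\leq\eta\quad\Longrightarrow\quad|a|\leq\theta.
\end{equation}
Indeed, $\varrho(h_{a,q};0,1)$ is continuous in $a$, vanishes only at $a=0$, and has a positive lower limit as $|a|\to\infty$.

\begin{prop}\label{track}
Let $\|W_n-W_\ga\|\to0$, and let $u_n$ be local minimizers for $W_n$ in $B_1$ with $u_n\to h$ in $L^2(B_1)$. Then there are points $x_n\to0$ such that
$$
\sup_{0<r\leq1/2}\varrho(u_n;x_n,r)\to0.
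$$
\end{prop}
\begin{proof}
Fix $0<\theta<1/8$ with $3C_1\theta\leq\eta_*$, take $\eta$ from \eqref{center}, and let $r_j:=2^{-j}$. A chain for $u_n$ is a finite or infinite sequence $y_0=0,y_1,y_2,\dots$ such that
$$
|y_{j+1}-y_j|\leq\theta r_j,\qquad\varrho(u_n;y_j,r_j)\leq\eta.
$$
For large $n$, the single point $y_0$ is a chain. In any chain, $|y_N-y_j|\leq2\theta r_j$ for $j\leq N$. Applying \eqref{shift} with $r_j/4\leq s\leq r_j/2$, we get
\begin{equation}\label{chain}
\varrho(u_n;y_N,s)\leq3C_1\theta\qquad\text{for }r_N/4\leq s\leq1/2.
\end{equation}

We claim that for large $n$ every finite chain can be extended. If not, then along a subsequence there are chains with last index $N=N(n)$ that cannot be extended. Let $U_n:=u_n(y_N+r_N\,\cdot)$. After passing to a further subsequence, there are two cases.
\begin{itemize}
\item The indices $N(n)$ are constant and the points $y_N$ converge. Then $U_n$ converges in $L^2(B_1)$ to a translate of $h$.
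\item $N(n)\to\infty$. By Lemma \ref{basic} and \eqref{chain}, $U_n$ converges locally to a map that satisfies the assumptions of Proposition \ref{liouville}.
\end{itemize}
In both cases $U_n\to h_{a,q}$ in $L^2(B_1)$, and $\varrho(h_{a,q};0,1)\leq\eta$. By \eqref{center}, $|a|\leq\theta$. For $y_{N+1}:=y_N+r_Na$, we have $\varrho(u_n;y_{N+1},r_{N+1})=\varrho(U_n;a,1/2)\to0$. So the chain can be extended, which proves the claim.

For large $n$ we thus obtain an infinite chain. Its limit $x_n$ satisfies $|x_n|\leq2\theta$, and $\varrho(u_n;x_n,s)\leq3C_1\theta$ for all $s\leq1/2$ by \eqref{chain}. Since $\theta$ is arbitrary, a diagonal argument completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence} (4)]
Let $\|W_n-W_\ga\|\to0$, let $g_n\to h$ in $C^1(\pa B_1)$, and let $u_n$ be minimizers for $W_n$ with traces $g_n$. It is enough to prove the conclusion for all large $n$.

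Write $g_n=e^{\zeta_n}h$ with $\zeta_n\to0$ in $C^1(\pa B_1)$. The competitors $e^{|x|\zeta_n(\hat x)}h$ converge to $h$ in $H^1(B_1)$. Hence
$$
\limsup_{n\to\infty}\int_{B_1}W_n(u_n,\G(u_n))\ud x\leq\int_{B_1}W_\ga(\G(h))\ud x.
$$
By lower semicontinuity, every weak limit of $u_n$ is a minimizer for $W_\ga$ with trace $h$. By the third part of the theorem, $u_n\to h$ in $L^2(B_1)$. Let $x_n$ be given by Proposition \ref{track}.

For any radii $s_n\in(0,1/4]$, a subsequence of $u_n(x_n+2s_n\,\cdot)$ converges in $L^2(B_1)$ to some $hq$. By Lemma \ref{basic}, these maps are eventually smooth near $\pa B_{1/2}$ and converge there in $C^1$. Since $|x||\na h|=\sqrt2$, it follows that for large $n$ the map $u_n$ is smooth in $0<|x-x_n|\leq1/4$, with $1\leq|x-x_n||\na u_n|\leq2$. By Lemma \ref{basic} again, $u_n$ is eventually smooth in $B_{1/2}\setminus B_{1/8}$. Finally, $u_n$ is discontinuous at $x_n$, because none of its rescalings at $x_n$ is close to a constant.
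\end{proof}

\subsection{Point defects for the Landau-de Gennes functional}

\begin{proof}[Proof of Corollary \ref{existenceLdG}]
We first express $\G$ as a polynomial in $\Q$ and $\na\Q$. For $\Q:\om\to\Ss_0$, define vectors $w_k$ and a matrix $\mathbf A(\Q)$ by
$$
[w_k]:=(\pa_k\Q)\Q-\Q\,\pa_k\Q,\qquad\mathbf A(\Q):=4(\tr\Q^2)\I-6\Q^2.
$$
For $\Q\in\cN$, the eigenvalue of $\mathbf A(\Q)$ along $\n_a$ is $2(\lda_b-\lda_c)^2$, where $\{a,b,c\}=\{1,2,3\}$. So $\det\mathbf A(\Q)=\det\mathbf A(\D)>0$ on $\cN$. If $\Q=\Pi(u)$, then \eqref{dQ} gives $w_k=\mathbf A(\Q)\G_k(u)$.

Let $\mathbf P(\Q,\na\Q)$ be the matrix with columns $\operatorname{adj}(\mathbf A(\Q))\,w_k/\det\mathbf A(\D)$. It is polynomial, it is linear in $\na\Q$, and it equals $\G(u)$ when $\Q=\Pi(u)$. Under an orthogonal change of frame it transforms as a pseudotensor. Fix $\ga>1/3$ and set
\begin{equation}\label{F0}
F_0(\Q,\na\Q):=c_0|\na\Q|^2+|\mathbf P|^2+\ga(\tr\mathbf P)^2.
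\end{equation}
This density is frame-indifferent, and $\|W_{F_0}-W_\ga\|\leq Cc_0$. If $c_0$ and $\delta$ are small, then $\Q_b=\Pi(g)$, where $g$ and $W=W_F$ satisfy the assumptions of Theorem \ref{existence} (4).

The minimizers $\Q_\va$ exist by the direct method. Let $E_0<\infty$ be the minimum of $\int_{B_1}F$ over $\cN$-valued maps with trace $\Q_b$. Then $E_\va(\Q_\va,B_1)\leq E_0$. So a subsequence of $\Q_{\va_n}$ converges weakly in $H^1$ and a.e. to some $\Q_0$ with trace $\Q_b$, and $f_b(\Q_0)=0$ by Fatou's lemma. By lower semicontinuity, $\Q_0$ attains $E_0$, and $\int F(\Q_{\va_n},\na\Q_{\va_n})\to E_0$. Both $\int c|\na\Q|^2$ and $\int(F-c|\na\Q|^2)$ are lower semicontinuous, so each of them converges. Hence the convergence is strong in $H^1$. By Lemma \ref{lift}, $\Q_0=\Pi(u)$ for a minimizer $u$ for $W_F$ with trace $g$, and Theorem \ref{existence} (4) completes the proof.
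\end{proof}

\appendix

\section{Some results on minimizers of quadratic energies}\label{appendix}

\begin{proof}[Proof of Lemma \ref{basic}]
We use the projection lemma of \cite{HKL86,HKL88}. Let $U$ be a ball or an annulus, and let $v\in H^1(U,\R^4)$ satisfy $|v|=1$ on $\pa U$. Then there is $w\in H^1(U,\Ss^3)$ with the same trace and $\int_U|\na w|^2\leq C\int_U|\na v|^2$, where $C$ is absolute.

We apply it to $v=c+(1-\varphi)(u-c)$, where $c\in\R^4$ and $\varphi$ is a cut-off function between $B_s$ and $B_t$. Minimality gives
$$
\int_{B_s}|\na u|^2\leq C\int_{B_t\setminus B_s}|\na u|^2+\frac C{(t-s)^2}\int_{B_t}|u-c|^2.
$$
By hole filling and iteration \cite[Chapter V]{G83},
\begin{equation}\label{cacc}
\int_{B_r}|\na u|^2\leq\frac C{r^2}\int_{B_{2r}}|u-c|^2.
\end{equation}
The choice $c=0$ proves the first property.

For the second property, let $u_n$ be local minimizers for $W_n$ in $B_1$ with $\va_n^2:=\int_{B_1}|\na u_n|^2\to0$, and let $c_n$ be their means. Along a subsequence, $u_n\to q\in\Ss^3$ in $L^2$, $(u_n-c_n)/\va_n\rightharpoonup v$ in $H^1$, and the coefficients of $W_n$ converge uniformly to those of a form $W$. Then $\G(u_n)/\va_n\rightharpoonup\na(v\bar q)$. The variations $e^{t\zeta}u_n$ give
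$$
\Big|\int D_\G W_n(u_n,\G(u_n)):\na\zeta\Big|\leq C\va_n^2\|\zeta\|_{L^\infty}.
$$
So $v\bar q$ solves an elliptic system with constant coefficients, and $\int_{B_{2\theta}}|v-v(0)|^2\leq C\theta^5$ for $\theta<1/4$. By \eqref{cacc},
$$
\limsup_{n\to\infty}\frac1{\theta\va_n^2}\int_{B_\theta}|\na u_n|^2\leq C\theta^2.
$$
Fix $\theta$ with $C\theta<1$. It follows that once $r^{-1}\int_{B_r}|\na u|^2$ is below a threshold depending only on $\Lambda$, it decreases by the factor $\theta$ when $r$ is replaced by $\theta r$. Iteration and Morrey's lemma give a uniform $C^{0,1/2}$ estimate. The $C^{1,1/2}$ estimate and smoothness then follow from the regularity theory for H\"older continuous solutions of elliptic systems with quadratic growth \cite[Chapter VI]{G83}.

For the third property, the first one gives a subsequence with $u_n\rightharpoonup u$ in $H^1_\loc$ and $|\na u_n|^2\mathrm dx\rightharpoonup\mu$ as measures. Let $w$ be $\Ss^3$-valued and equal to $u$ outside a ball $B_s\subset\subset\om$. Choose $t>s$ with $B_t\subset\subset\om$ and $\mu(\pa B_t)=0$. We compare $u_n$ with the map that equals $w$ in $B_t$ and is obtained, in $A=B_{t+\tau}\setminus B_t$, by projecting the linear interpolation of $u$ and $u_n$. This gives
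$$
\limsup_{n\to\infty}\int_{B_t}W_n(u_n,\G(u_n))\leq\int_{B_t}W(w,\G(w))+C\mu(\overline A).
$$
The last term tends to zero with $\tau$. By lower semicontinuity, $u$ is a local minimizer. The choice $w=u$ shows that the energies converge, and ellipticity then gives strong convergence. Where $u$ is smooth, its scaled energy on small balls is less than $\va_0/2$. So the second property applies to $u_n$ on these balls for large $n$, and the $C^1$ convergence follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA81} W. K. Allard and F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981), 215--265.

\bibitem{AL88} F. J. Almgren and E. H. Lieb, \emph{Singularities of energy minimizing maps from the ball to the sphere: examples, counterexamples, and bounds}, Ann. of Math. 128 (1988), 483--530.

\bibitem{AMN21} L. Ambrozio, F. C. Marques, and A. Neves, \emph{Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces}, arXiv preprint, 2021.

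\bibitem{BC07} F. Bethuel and D. Chiron, \emph{Some questions related to the lifting problem in Sobolev spaces}, Contemp. Math. 446 (2007), 125--152.

\bibitem{BBM00} J. Bourgain, H. Brezis, and P. Mironescu, \emph{Lifting in Sobolev spaces}, J. Anal. Math. 80 (2000), 37--86.

\bibitem{BCL86} H. Brezis, J.-M. Coron, and E. H. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986), 649--705.

\bibitem{C17} G. Canevari, \emph{Line defects in the small elastic constant limit of a three-dimensional Landau-de Gennes model}, Arch. Ration. Mech. Anal. 223 (2017), 591--676.

\bibitem{CFW26} G. Canevari, H. Fu, and W. Wang, \emph{Asymptotics of minimizers for Ginzburg-Landau-type functionals in high dimensions}, arXiv:2605.04442.

\bibitem{FWWZ26} H. Fu, H. Wang, W. Wang, and Z. Zhang, \emph{On the absence of point defects in biaxial Landau-de Gennes models}, arXiv:2608.04908.

\bibitem{GM20} J. A. G\'alvez and P. Mira, \emph{Uniqueness of immersed spheres in three-manifolds}, J. Differential Geom. 116 (2020), 459--480.

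\bibitem{G19} A. Gastel, \emph{Regularity issues for Cosserat continua and $p$-harmonic maps}, SIAM J. Math. Anal. 51 (2019), 4287--4310.

\bibitem{G83} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem{GV84} E. Govers and G. Vertogen, \emph{Elastic continuum theory of biaxial nematics}, Phys. Rev. A 30 (1984), 1998--2000.

\bibitem{HKL86} R. Hardt, D. Kinderlehrer, and F.-H. Lin, \emph{Existence and partial regularity of static liquid crystal configurations}, Comm. Math. Phys. 105 (1986), 547--570.

\bibitem{HKL88} R. Hardt, D. Kinderlehrer, and F.-H. Lin, \emph{Stable defects of minimizers of constrained variational principles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988), 297--322.

\bibitem{HL89} R. Hardt and F.-H. Lin, \emph{Stability of singularities of minimizing harmonic maps}, J. Differential Geom. 29 (1989), 113--123.

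\bibitem{H87} F. H\'elein, \emph{Minima de la fonctionnelle \'energie libre des cristaux liquides}, C. R. Acad. Sci. Paris 305 (1987), 565--568.

\bibitem{K26} J. Krantz, \emph{Partial regularity of stable stationary harmonic maps into certain Lie groups}, arXiv:2605.03809.

\bibitem{L87} F.-H. Lin, \emph{A remark on the map $x/|x|$}, C. R. Acad. Sci. Paris 305 (1987), 529--531.

\bibitem{LLW20} J. Lin, Y. Li, and C. Wang, \emph{On static and hydrodynamic biaxial nematic liquid crystals}, arXiv:2006.04207.

\bibitem{LMT87} L. Longa, D. Monselesan, and H.-R. Trebin, \emph{An extension of the Landau-Ginzburg-de Gennes theory for liquid crystals}, Liquid Crystals 2 (1987), 769--796.

\bibitem{L88} S. Luckhaus, \emph{Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. 37 (1988), 349--367.

\bibitem{MZ10} A. Majumdar and A. Zarnescu, \emph{Landau-de Gennes theory of nematic liquid crystals: the Oseen-Frank limit and beyond}, Arch. Ration. Mech. Anal. 196 (2010), 227--280.

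\bibitem{MMPR22} W. H. Meeks III, P. Mira, J. P\'erez, and A. Ros, \emph{Constant mean curvature spheres in homogeneous three-spheres}, J. Differential Geom. 120 (2022), 307--343.

\bibitem{M79} N. D. Mermin, \emph{The topological theory of defects in ordered media}, Rev. Mod. Phys. 51 (1979), 591--648.

\bibitem{M76} J. Milnor, \emph{Curvatures of left invariant metrics on Lie groups}, Adv. Math. 21 (1976), 293--329.

\bibitem{SU82} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. 17 (1982), 307--335.

\bibitem{SU84} R. Schoen and K. Uhlenbeck, \emph{Regularity of minimizing harmonic maps into the sphere}, Invent. Math. 78 (1984), 89--100.

\bibitem{WZ24} W. Wang and Z. Zhang, \emph{Landau-de Gennes model with sextic potentials: asymptotic behavior of minimizers}, arXiv preprint, 2024.

\end{thebibliography}

\end{document}
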